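\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ran}{\mathbb{R}_{\textnormal{an}}}
\newcommand{\Rae}{\mathbb{R}_{\textnormal{an,exp}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\begin{center}
{\Large\bf Embedding and Cartan's Theorems for Real Analytic Manifolds Definable in $\Rae$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small {\bf Abstract.}
We prove that every real analytic manifold definable in $\Rae$ has a closed embedding into a Euclidean space which is definable and real analytic, and that Cartan's Theorems A and B hold for its definable coherent sheaves. The ring of definable real analytic functions on such a manifold is Noetherian, regular and excellent. It satisfies the real Nullstellensatz, and Hilbert's 17th problem has a positive solution in it.}

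\section*{Introduction}

O-minimal structures provide classes of sets and functions with strong finiteness properties (see Van den Dries~\cite{vdD}). The structure most used in applications is $\Rae$, which is generated by the restricted analytic functions and the global exponential function (see~\cite{DMM,DM}). We develop global real analytic geometry inside this structure.

The classical theory rests on two results. By Morrey~\cite{Mo} and Grauert~\cite{Gr}, a real analytic manifold embeds into a Euclidean space. By Cartan~\cite{Ca}, its coherent sheaves are then generated by global sections and have no higher cohomology. On a non-compact manifold the proofs give no control at infinity, so there is no reason for the functions they produce to be definable.

\medskip
{\bf Question}

{\it Do the embedding theorem and Cartan's theorems hold for real analytic manifolds, maps and sheaves which are definable in $\Rae$?}
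\medskip

The classical arguments begin by passing to a complex neighborhood, and this step has been studied in the definable setting under the name of global complexification. Kaiser~\cite{Ka} showed that a real analytic globally subanalytic function has a globally subanalytic holomorphic extension. Opris~\cite{Op} proved the corresponding result for restricted log-exp-analytic functions and asked whether it holds for all of $\Rae$.

Complexification alone does not answer the question above. It is available for semialgebraic functions, and yet there are Nash manifolds without a Nash embedding (Shiota~\cite{Sh}), and the sheaf of Nash functions on $\R$ has non-zero first cohomology (Hubbard~\cite{Hu}). Nor can one appeal to a definable theory of Stein spaces. Oka's coherence theorem holds definably (Bakker et al.~\cite{BBT}), but Grauert's direct image theorem fails (Esnault et al.~\cite{EK}), and in $\Rae$ even the unit disc has non-zero coherent cohomology. For the latter see Dembner~\cite{De}, who obtains vanishing theorems for complex curves without punctures in $\Ran$ and related structures.

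On the positive side, definable embeddings exist in the class $C^r$ for finite $r$ (Kawakami~\cite{Kw}) and, in structures such as $\Rae$, in the class $C^\infty$ (Fischer~\cite{Fi}). These classes have partitions of unity. For definable real analytic functions it is known that descending chains of zero sets are stationary (see~\cite{El,Ka2}). Elkhadiri~\cite[Problem 2.4]{El} asked whether these functions form a Noetherian ring, as Nash functions do (Risler~\cite{Ri}).

We answer the question above positively. The manifolds are abstract ones, given by a finite definable atlas.

\medskip
{\bf Theorem A.} {\it Every $n$-dimensional real analytic manifold definable in $\Rae$ has a closed embedding into $\R^{2n+1}$ which is real analytic and definable in $\Rae$.}

\medskip
{\bf Example.} Theorem A applies to every abstract Nash manifold and to the real manifold underlying a definable complex manifold. It also has content for open subsets of $\R^n$. If $\Gamma\subset\R^2$ is the closure of $\{(x,e^{-1/x})\mid x>0\}$, it yields a definable real analytic function on $\R^2\setminus\Gamma$ which tends to infinity at every point of $\Gamma$.

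\medskip
In the next result, sheaves and cohomology refer to the site of definable open sets with finite covers.

\medskip
{\bf Theorem B.} {\it Let $M$ be a real analytic manifold definable in $\Rae$ and let $\cF$ be a coherent module over its sheaf of definable real analytic functions. Then $\cF$ is generated by finitely many global sections, and $H^q(M,\cF)=0$ for all $q\geq1$.}

\medskip
For instance, a system of linear equations with definable real analytic coefficients has a global definable real analytic solution as soon as it has a formal solution at every point. The first part of our third result solves Elkhadiri's problem for $\Rae$.

\medskip
{\bf Theorem C.} {\it Let $M$ be a real analytic manifold definable in $\Rae$ and let $\cO(M)$ be the ring of definable real analytic functions on $M$.
\begin{itemize}
\item[(1)] $\cO(M)$ is Noetherian, regular and excellent.
\item[(2)] If $M$ is connected, every non-negative $f\in\cO(M)$ is a sum of squares in the fraction field of $\cO(M)$.
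\item[(3)] A function $f\in\cO(M)$ vanishes on the zero set of an ideal $\mathfrak a$ if and only if $f^{2m}+g_1^2+\dots+g_l^2\in\mathfrak a$ for some $m\in\N$ and $g_1,\dots,g_l\in\cO(M)$.
\end{itemize}}

The proofs depend on a uniformity statement, Theorem~\ref{uniform}. Around each point, a definable real analytic function belongs after rescaling to one of finitely many holomorphic families with compact parameter set. This gives global complexification, and so answers the question of Opris, but it says more. Any construction which depends holomorphically on parameters can be applied to these families, and the result is definable even if the construction involves integrals or infinitely many steps. In this way we solve the Cousin problem on $\R^n$. For Theorem A we cut a manifold into two pieces which are already embedded, and arrange that the embeddings differ by a map tangent to the identity along a hyperplane. At a small enough scale this map is close to the identity, and an iteration splits it into one factor for each side.

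Several tools are adapted from earlier work. The valuation theory in Section~2 follows~\cite{DMM}. Extraction of subseries and Cauchy integrals are used for related purposes in~\cite{Ka,Op}. The iteration in Section~4.1 is a version of Forstneri\v c's compositional splitting lemma~\cite[Section 4]{Fo}, and the merging of generators in Section~6 is the one from the classical proof of Cartan's theorems. Section~7 uses generic initial exponents as in Bierstone et al.~\cite{BM}. For compact manifolds Theorem C is classical (see Frisch~\cite{Fr}, Ruiz~\cite{Ru} and~\cite{ABR}).

Section~1 collects definitions and known facts, and Section~2 proves the uniformity statement. Sections~3 and~4 treat the additive and the compositional splitting problem. Theorems A, B and C are proved in Sections~5, 6 and~7.

\medskip
{\bf Notation:} We write $\N=\{1,2,\dots\}$, $\N_0=\N\cup\{0\}$, $\R_+=[0,\infty[$, $\R_-={}]-\infty,0]$ and $I=[-1,1]$. The norm $|z|$ is the maximum norm, $D^n(r):=\{z\in\C^n\mid |z|<r\}$, and $\overline D{}^n(r)$ is its closure. A holomorphic map is \emph{real} if it has real values at real points.

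\medskip
{\bf Conventions:} Definability refers to $\Rae$, with real parameters, and ``analytic'' stands for ``real analytic''. A \emph{cover} is a finite cover by definable open sets. ``Near $K$'' means on an open neighborhood of $K$, which is definable if the objects in question are. ``Piecewise'' refers to a finite definable partition.

\section{Definable Analytic Manifolds}

We use definable choice and the fact that a cover of a closed definable set can be shrunk to a covering by closed definable sets~\cite[Chapter 6]{vdD}. We also use analytic cell decomposition~\cite{DM}. Up to a permutation of coordinates, an analytic cell of dimension $d$ is the graph of a definable analytic map on an open cell in $\R^d$, and this open cell is definably and analytically isomorphic to $\R^d$. In particular a definable analytic function on an analytic cell extends to one near the cell.

\begin{fact}[Van den Dries et al.~\cite{DMM,DM}]\label{terms}
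Every definable function is piecewise a composition of globally subanalytic functions, $\exp$ and $\log$. Every definable function $\R\to\R$ is eventually bounded by an iterate of $\exp$.
\end{fact}

\begin{fact}[Lion et al.~\cite{LR}]\label{prep}
Let $\gamma:\R^m\times\R\to\R$ be globally subanalytic. There is a globally subanalytic cell decomposition such that, on each cell with open fibers over $\R^m$,
\[
\gamma(u,x)=a(u)|x-\vartheta(u)|^{q}\,W\bigl(b_1(u)|x-\vartheta(u)|^{p_1},\dots,b_s(u)|x-\vartheta(u)|^{p_s}\bigr).
\]
Here $a,b_j,\vartheta$ are globally subanalytic, $q,p_j\in\Q$, $x\neq\vartheta(u)$, the arguments of $W$ lie in $I$, and $W$ is analytic and positive near $I^s$. Moreover $\vartheta=0$ or $|x-\vartheta(u)|<|x|$ on the cell.
\end{fact}

\begin{definition}
A \textbf{definable analytic manifold} is a Hausdorff space $M$ with a finite atlas of charts onto definable open subsets of $\R^n$ whose transition maps are definable and analytic. From now on we simply say \emph{manifold}. We write $\cO(M)$ for the ring of definable analytic functions on $M$. We call $M$ \textbf{affine} if there is a definable analytic closed embedding (that is, a proper injective immersion) $M\to\R^N$ for some $N$. A definable open subset of $M$ is \textbf{Euclidean} if it is definably and analytically isomorphic to $\R^n$.
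\end{definition}

\begin{definition}
On $\R^n$ let $E_0(y):=y_1^2+\dots+y_n^2$ and $E_{j+1}:=\exp(E_j)$. A \textbf{gauge} is a function $\delta=c/E_k$ with $k\in\N$ and $0<c\leq1$.
\end{definition}

\begin{remark}\label{gauge}
If $K\subset\R^n$ is closed and $\varepsilon:K\to\R_{>0}$ is continuous and definable, there is a gauge with $\delta<\varepsilon$ on $K$. To see this apply Fact~\ref{terms} to $r\mapsto\max\{1/\varepsilon(y)\mid y\in K,\ E_0(y)\leq r\}$.
\end{remark}

\begin{lemma}\label{charts}
Every manifold has a cover by Euclidean sets.
\end{lemma}

\begin{proof}
It suffices to show that an analytic cell contained in a definable open $U\subset\R^n$ has a Euclidean neighborhood in $U$. By the description of cells above, a definable neighborhood of the cell can be identified with $\R^d\times\R^{n-d}$ so that the cell becomes $\R^d\times\{0\}$. For a suitable gauge $\delta$ on $\R^d$ the Euclidean set $\{(y,w)\mid |w|<\delta(y)\}$ is contained in $U$.
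\end{proof}

\section{Definable Families of Analytic Germs}

\begin{definition}
Let $T$ be a definable set.
\begin{itemize}
\item[(a)] A \textbf{definable family of germs} over $T$ is a definable function $f$ on a subset of $T\times\R^n$ such that each $f_t:=f(t,\cdot)$ is defined and analytic near $0$.
\item[(b)] Such a family is \textbf{presentable} if piecewise on $T$ we have
\[
f_t(x)=c(t)\,G\bigl(b(t),x/r(t)\bigr)
\]
as germs at $0$. Here $c$ and $r>0$ are definable functions, $b$ is a definable map into a compact set $B\subset\R^k$, and $G$ is analytic near $B\times\{0\}$.
\item[(c)] A family $(g_t)_{t\in T}$ of maps on $\overline D{}^n(R)$ is a \textbf{compact family} if piecewise $g_t=H(\beta(t),\cdot)$, where $\beta$ is a definable map into a compact set $B\subset\R^k$ and $H$ is real and holomorphic near $B\times\overline D{}^n(R)$.
\end{itemize}
\end{definition}

\begin{remark}\label{basic}
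\begin{itemize}
\item[(1)] Let $B\subset\R^k$ be compact and let $J$ be a compact semialgebraic subset of $\C^n$ or of the Riemann sphere. If $H$ is holomorphic near $B\times J$ and $\beta:T\to B$ is definable, then $H(\beta(t),z)$ is definable on $T\times J$. Indeed we can enlarge $B$ to a finite union of closed boxes, and then $H|_{B\times J}$ is globally subanalytic.
\item[(2)] If $f$ is presentable and $(L_t)$ is a definable family of linear maps, then $(f_t\circ L_t)$ is presentable. Divide $r$ by $1+\|L_t\|$ and adjoin the entries of $L_t/(1+\|L_t\|)$ to $b$.
\item[(3)] If $f$ is presentable, there is a definable $\rho_0>0$ such that for every definable $0<\rho\leq\rho_0$ the germs $f_t(\rho(t)z)-f_t(0)$ extend to a compact family on $\overline D{}^n(1)$. Indeed, let $G$ be holomorphic near $B\times\overline D{}^n(\varepsilon)$, and put $\rho_0:=\varepsilon r/(1+|c|)$ and $\mu:=\rho/r$. Then $\mu$ and $|c\mu|$ are at most $\varepsilon$, and
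\[
f_t(\rho z)-f_t(0)=c\mu\cdot\frac{G(b,\mu z)-G(b,0)}{\mu}.
\]
The quotient is holomorphic also at $\mu=0$.
\end{itemize}
\end{remark}

Our aim is to show that every definable family of germs is presentable.

\subsection{Valuations}

Let $\mathbb U$ be a sufficiently saturated elementary extension of $\Rae$, and let $v$ be the valuation whose ring is the convex hull of $\R$. An \emph{analytic subfield} is a subset $K\supset\R$ of $\mathbb U$ closed under all globally subanalytic functions. Its value group $v(K)$ is a $\Q$-vector space. We write $K\langle S\rangle$ for the analytic subfield generated by $K\cup S$. This is the definable closure in the o-minimal structure $\Ran$, so it has the exchange property.

\begin{lemma}\label{value}
Let $K$ be an analytic subfield and $y\in\mathbb U\setminus K$. If $v(y-\theta)\in v(K)$ for all $\theta\in K$, then $v(K\langle y\rangle)=v(K)$. If $\theta\in K$ and $v(y-\theta)\notin v(K)$, then $v(K\langle y\rangle)=v(K)\oplus\Q\,v(y-\theta)$.
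\end{lemma}

\begin{proof}
By Fact~\ref{prep} the value of a non-zero element of $K\langle y\rangle$ lies in $v(K)+\Q\,v(y-\theta')$ for some $\theta'\in K$. If $v(y-\theta)\notin v(K)$, then $v(y-\theta')=\min\{v(y-\theta),v(\theta-\theta')\}$. Both assertions follow.
\end{proof}

\begin{lemma}\label{member}
Let $R\supset\R$ be an elementary substructure of $\mathbb U$, let $\xi>0$ be smaller than all positive elements of $R$, and put $K:=R\langle\xi\rangle$. Let $y$ be in the definable closure of $R\cup\{\xi\}$. If $v(y-\theta)\in v(K)$ for all $\theta\in K\setminus\{y\}$, then $y\in K$.
\end{lemma}

\begin{proof}
Call $S\subset\mathbb U_{>0}$ \emph{free} if the values of its elements are $\Q$-linearly independent modulo $v(R)$. In that case, by Lemma~\ref{value}, every positive element of $R\langle S\rangle$ is a product of a positive element of $R$, rational powers of elements of $S$, and an element of value $0$. The logarithm is globally subanalytic on compact subintervals of $\R_{>0}$. Hence $R\langle S\rangle$ is closed under $\log$ as soon as it contains $\log S$.

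Let $\ell_0:=1/\xi$ and $\ell_{j+1}:=\log\ell_j$. We have $\ell_j>R$ and $\ell_j>\ell_{j+1}^m$ for all $m\in\N$, so $S_0:=\{\xi,\ell_1,\ell_2,\dots\}$ is free. By Zorn's lemma there is a maximal free $S\supset S_0$ with $\log S\subset L:=R\langle S\rangle$. Let $h\in L$. By maximality $v(e^h)=v(a)$ for some positive $a\in L$. Then $h-\log a$ is an element of $L$ bounded by a real number, so $e^h=a\,e^{h-\log a}\in L$. Thus $L$ is closed under $\exp$, and $y\in L$ by Fact~\ref{terms}.

Choose distinct $m_1,\dots,m_k\in S\setminus\{\xi\}$ with $y\in K':=K\langle m_1,\dots,m_k\rangle$. The space $v(K')/v(K)$ has dimension $k$. Suppose $y\notin K$. By exchange, $K'$ is generated over $K\langle y\rangle$ by $k-1$ elements. By Lemma~\ref{value} each of them raises the dimension by at most one, and $v(K\langle y\rangle)=v(K)$. This is a contradiction.
\end{proof}

\subsection{The Univariate Case}

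\begin{lemma}\label{one}
Every definable family $f$ of germs in one variable is presentable.
\end{lemma}

\begin{proof}
Let $\tau\in T(\mathbb U)$. By model theoretic compactness it suffices to find a definable $T_0\subset T$ with $\tau\in T_0(\mathbb U)$ over which $f$ is presentable. We start with $T_0=T$ and shrink it finitely often, always keeping $\tau$. Let $R$ be the definable closure of $\R$ and $\tau$, choose $\xi$ and $K$ as in Lemma~\ref{member}, and put $y:=f_\tau(\xi)$.

Let $\theta\in K$. Then $\theta=\gamma(u(\tau),\xi)$ with $\gamma$ globally subanalytic and $u$ definable. Apply Fact~\ref{prep} to $\gamma$. After shrinking $T_0$, the cell containing $(u(\tau),\xi)$ contains $(u(t),x)$ for each $t\in T_0$ and all sufficiently small $x>0$. Letting $x\to0$ we see that $\vartheta(u(t))=0$, and that $b_j(u(t))=0$ whenever $p_j<0$. Let $p$ be a common denominator of the exponents and take $N\in\N$ with $N+pq\geq0$. Then $x^N\gamma(u(t),x^p)$ agrees for small $x>0$ with a germ of the form
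\[
g_t(x)=c(t)\,G\bigl(b(t),x/r(t)\bigr)
\]
as in the definition of presentability. Here one chooses $r(t)>0$ such that $(u(t),r(t)^p)$ lies in the cell, and takes the arguments of $W$ at this point for $b(t)$.

Now $h_t(x):=x^Nf_t(x^p)-g_t(x)$ is a definable family of germs. If $h_t\neq0$, its order at $0$ is $\lim_{x\to0}xh_t'(x)/h_t(x)$. This function of $t$ is definable and integer valued, so it takes finitely many values. After shrinking $T_0$ we are in one of two cases.
\begin{itemize}
\item[(i)] $h_t=0$ for all $t\in T_0$. Evaluating at $(\tau,\xi^{1/p})$ gives $y=\theta$.
\item[(ii)] There is $j$ such that $\lambda(t):=\lim_{x\to0}h_t(x)/x^j\in\R\setminus\{0\}$ for all $t\in T_0$. Then $y\neq\theta$ and $v(y-\theta)=v(\lambda(\tau))+\frac{j-N}{p}v(\xi)\in v(K)$.
\end{itemize}
Since $\theta$ was arbitrary, Lemma~\ref{member} gives $y\in K$. We may therefore run the argument with $\theta=y$, and then (i) holds. Write $G=\sum_jG_j(b)X^j$. By Cauchy's inequalities $G^\flat:=\sum_jG_{N+pj}(b)X^j$ is analytic near $B\times\{0\}$. Comparing coefficients in $x^Nf_t(x^p)=g_t(x)$ gives $f_t(x)=c\,r^{-N}G^\flat(b,x/r^p)$.
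\end{proof}

\subsection{The Multivariate Case}

\begin{theorem}\label{present}
Every definable family $f$ of germs in $n$ variables is presentable.
\end{theorem}

\begin{proof}
We use induction on $n$ and work piecewise on $T$. Let $n\geq2$ and write $x=(x',s)\in\R^{n-1}\times\R$. Lemma~\ref{one}, with parameters $(t,w)\in T\times\R^{n-1}$, gives piecewise
\begin{equation}\label{lines}
f_t(sw,s)=c(t,w)\,G\bigl(b(t,w),s/r(t,w)\bigr)
\end{equation}
as germs in $s$. By analytic cell decomposition and definable choice there is a definable $w_0(t)$ such that a single formula~\eqref{lines} holds for all $t$ and all $w$ close to $w_0(t)$, with $c,b,r$ analytic in $w$. By Remark~\ref{basic}(2) we may replace $f_t(x',s)$ by $f_t(x'+sw_0(t),s)$ and assume $w_0=0$. Both sides of~\eqref{lines} are analytic at $(w,s)=(0,0)$, so they agree as germs there.

Apply the inductive hypothesis and Remark~\ref{basic}(3) to $c$, $b$ and $1/r$, viewed as families of germs in $w$. For a definable $0<\rho(t)\leq\min\{1,r(t,0)\}$ we obtain compact families $H_1,H_2,H_3$ in $w$, vanishing at $w=0$, such that the right side of~\eqref{lines} at $(\rho w,\rho s)$ equals
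\[
\bigl(c(t,0)+H_1\bigr)\;G\Bigl(b(t,0)+H_2,\ \Bigl(\frac{\rho}{r(t,0)}+\rho H_3\Bigr)s\Bigr).
\]
After division by $1+|c(t,0)|$ this depends on $t$ only through bounded definable quantities. At $(w,s)=(0,0)$ the argument of $G$ lies in $B\times\{0\}$. So we have a presentation
\[
f_t(sw,s)=c^*(t)\,G^*\bigl(b^*(t),w/\rho,s/\rho\bigr)
\]
with $b^*$ taking values in a compact set $B^*$. Write $G^*=\sum G_{\alpha,l}(b^*)X^\alpha S^l$, and let $|\alpha|$ denote the sum of the entries of $\alpha$. By Cauchy's inequalities
\[
G^\flat:=\sum_{\alpha\in\N_0^{n-1},\ j\in\N_0}G_{\alpha,|\alpha|+j}(b^*)X^\alpha S^j
\]
is analytic near $B^*\times\{0\}$. The substitution $x'=sw$ turns $(x')^\alpha s^j$ into $w^\alpha s^{|\alpha|+j}$. Hence $f_t(x',s)=c^*G^\flat(b^*,x'/\rho^2,s/\rho)$, and Remark~\ref{basic}(2) finishes the proof.
\end{proof}

The radius in Theorem~\ref{present} need not be locally bounded away from zero. For the germs of a single function this can be achieved.

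\begin{theorem}\label{uniform}
Let $U\subset\R^n$ be definable and open and let $f\in\cO(U)$. There is a continuous definable $\ell:U\to\R_{>0}$ such that $U$ contains the closed cube of radius $\ell(y)$ around each $y\in U$, and the functions
\[
z\mapsto f(y+\ell(y)z)-f(y),\qquad y\in U,
\]
extend to a compact family on $\overline D{}^n(1)$. The same then holds for every smaller positive definable function in place of $\ell$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{present} and Remark~\ref{basic}(3) to the germs $f(p+x)$, $p\in U$. We get a definable $0<\rho\leq1$ such that $U$ contains the closed cube of radius $\rho(p)$ around $p$, and a compact family with $f(p+\rho(p)z)-f(p)=H(\beta(p),z)$. By analytic continuation this holds for all $z\in I^n$. Put
\[
\ell(y):=\tfrac12\sup\{\rho(p)-|y-p|\mid p\in U\}.
\]
This function is definable, Lipschitz and positive on $U$. Choose $p=p(y)$ definably with $|y-p|+\ell(y)\leq\rho(p)$. For $w:=(y-p)/\rho(p)$ and $\nu:=\ell(y)/\rho(p)$ we have $|w|+\nu\leq1$ and
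\[
f(y+\ell(y)z)-f(y)=H(\beta(p),w+\nu z)-H(\beta(p),w).
\]
This is a compact family with parameters $(\beta(p),w,\nu)$. Decreasing $\ell$ only decreases $\nu$.
\end{proof}

\begin{corollary}\label{complex}
Every $f\in\cO(U)$ extends to a definable holomorphic function on an open neighborhood of $U$ in $\C^n$.
\end{corollary}

\begin{proof}
The Taylor series of $f$ at $y$ converges on $y+D^n(\ell(y))$. If two of these polydiscs meet, their intersection is convex and contains real points, so the two series agree on it. The resulting holomorphic function is definable on the open set $\{y+iy'\mid y\in U,\ |y'|<\ell(y)\}$ by Remark~\ref{basic}(1).
\end{proof}

We will also need that a gauge varies slowly at its own scale.

\begin{lemma}\label{slow}
Let $\delta=c/E_k$ be a gauge on $\R^N$. The functions
\[
\lambda_p(\eta):=\delta(p+\delta(p)\eta)/\delta(p),\qquad p\in\R^N,
\]
form a compact family on $\overline D{}^N(3)$. For fixed $k$ they tend to $1$ as $c\to0$, uniformly in $p$ and $\eta$.
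\end{lemma}

\begin{proof}
For $0\leq j<k$ put $\kappa_j:=\delta(p)(1+|p|)E_1(p)\cdots E_j(p)$. There is a constant $C$, independent of $p$ and $c$, with $\kappa_j\leq Cc$. By induction on $j$ we have $E_j(p+\delta(p)\eta)-E_j(p)=\kappa_jP_j$, where
\[
P_0:=\frac{2\sum_ip_i\eta_i+\delta(p)E_0(\eta)}{1+|p|},\qquad P_{j+1}:=\frac{e^{\kappa_jP_j}-1}{\kappa_j}.
\]
Each $P_j$ is a fixed entire function of $\eta$ and of the bounded quantities $p/(1+|p|)$, $\delta(p)/(1+|p|)$ and $\kappa_0,\dots,\kappa_{j-1}$. Finally $\lambda_p=\exp(-\kappa_{k-1}P_{k-1})$.
\end{proof}

\section{The Cousin Problem on Euclidean Space}

\begin{definition}
A \textbf{Cousin datum} on a manifold $M$ consists of a cover $(U_a)$ and functions $f_{ab}\in\cO(U_a\cap U_b)$ with $f_{ab}+f_{bc}=f_{ac}$. A \textbf{solution} on a definable open set $V$ is a family $g_a\in\cO(V\cap U_a)$ with $g_a-g_b=f_{ab}$. We say that $M$ has the \textbf{Cousin property} if every Cousin datum has a solution on $M$.
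\end{definition}

Two solutions on $V$ differ by an element of $\cO(V)$. For a function $F$ which is holomorphic near $\overline D{}^1(\rho)$ we set
\[
\mathcal C^\rho_\pm F(\sigma):=\mp\frac1{2\pi i}\int_{\Gamma_\pm}\frac{F(\zeta)}{\zeta-\sigma}\,d\zeta,\qquad \Gamma_\pm:=\{|\zeta|=\rho,\ \pm\operatorname{Re}\zeta\leq0\},
\]
with counterclockwise orientation. The half circle $\Gamma_\pm$ has distance $\rho$ from $\R_\pm$. The function $\mathcal C^\rho_\pm F$ is holomorphic on the complement of $\Gamma_\pm$ in the Riemann sphere, and it is real if $F$ is. On $D^1(\rho)$ we have $F=\mathcal C^\rho_-F-\mathcal C^\rho_+F$.

\begin{lemma}\label{additive}
Let $K\subset\R^N$ be closed and definable and let $f$ be definable and analytic near $K\times\{0\}$. There are definable analytic functions $f_\pm$ near $K\times\R_\pm$ with $f=f_--f_+$ near $K\times\{0\}$.
\end{lemma}

\begin{proof}
Let $f\in\cO(U)$ and take $\ell$ from Theorem~\ref{uniform}. By Remark~\ref{gauge} there is a gauge $\delta$ such that the open set $Y:=\{y\mid (y,0)\in U,\ \delta(y)<\ell(y,0)\}$ contains $K$. The functions $F_y(\zeta):=f(y,\delta(y)\zeta)-f(y,0)$, $y\in Y$, form a compact family on $\overline D{}^1(1)$. For $y\in Y$ put
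\begin{align*}
f_-(y,s)&:=f(y,0)+\mathcal C^1_-F_y(s/\delta(y)) &&\text{if } s<\delta(y)/2,\\
f_+(y,s)&:=\mathcal C^1_+F_y(s/\delta(y)) &&\text{if } s>-\delta(y)/2.
\end{align*}
Cauchy integrals depend holomorphically on parameters, so these functions are definable by Remark~\ref{basic}(1). For $y_0\in Y$ the Taylor series of $f$ at $(y_0,0)$ shows that $F_y(\zeta)$ is holomorphic in $(y,\zeta)$ near $\{y_0\}\times\overline D{}^1(1)$. So $f_\pm$ is analytic.
\end{proof}

\begin{lemma}\label{bands}
Let $X\subset\R^m$ be closed and definable, and let $X\times I$ be the union of finitely many relatively open definable sets $W_a$. Then $X$ is a finite union of closed definable sets $K$ with the following property. There are definable analytic functions $\theta_0,\dots,\theta_l$ near $K$ with $-1=\theta_0<\dots<\theta_l=1$ such that each band
\[
\{(u,s)\mid u\in K,\ \theta_{j-1}(u)\leq s\leq\theta_j(u)\}
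\]
is contained in some $W_a$.
\end{lemma}

\begin{proof}
The number of components of the fibers $(W_a)_u$ is bounded. So for every $u\in X$ there is a subdivision of $I$ into a bounded number of closed intervals, each contained in some $(W_a)_u$. Choose it definably. Partition $X$ into analytic cells on which the number of intervals and the indices $a$ are constant and the division points $\theta_j$ are analytic. Extend the $\theta_j$ to a neighborhood of the cell. Since the intervals are compact, the required conditions still hold on a relatively open definable neighborhood of the cell in $X$. Shrink this cover of $X$ to a closed one.
\end{proof}

\begin{theorem}\label{cousin}
The manifold $\R^n$ has the Cousin property.
\end{theorem}

\begin{proof}
The map $\R\times\R^n\to\R^n$, $(r,y)\mapsto ry$, has the definable analytic section $x\mapsto(r(x),x/r(x))$, where $r(x):=\sqrt{1+E_0(x)}$. The image of this section lies in $\R\times I^n$. So it suffices to show that a given Cousin datum on $\R^{1+n}$ has a solution near $\R\times I^n$.

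Put $X_i:=\R\times I^i$. Call a definable set $S\subset X_i$ \emph{good} if there is a solution near $S\times I^{n-i}$. We show by descending induction that $X_i$ is a finite union of good relatively open sets. This is clear for $i=n$.

Assume it for some $i\geq1$, and let $K\subset X_{i-1}$ and $\theta_0,\dots,\theta_l$ be given by Lemma~\ref{bands}. Let $A_j$ be the product of the $j$-th band with $I^{n-i}$. There is a solution near each $A_j$. Suppose we have one near $A_1\cup\dots\cup A_j$. Subtracting from it the solution near $A_{j+1}$ gives a definable analytic function $f$ near
\[
\{(u,s,y)\mid u\in K,\ s=\theta_j(u),\ y\in I^{n-i}\}.
\]
Apply Lemma~\ref{additive} to the closed set $K\times I^{n-i}$, with $s-\theta_j(u)$ as last coordinate. Subtract $f_-$ from the first solution and $f_+$ from the second. The new solutions agree near the displayed set. Using the first where $s<\theta_j(u)$ and the second where $s>\theta_j(u)$ we obtain a solution near $A_1\cup\dots\cup A_{j+1}$.

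So there is a solution on a definable open $V\supset K\times I^{n-i+1}$. The set of $u\in X_{i-1}$ with $\{u\}\times I^{n-i+1}\subset V$ is good and contains $K$. It is relatively open because $I$ is compact. This completes the induction.

Finally $X_0=\R$ can be cut at finitely many points into good closed intervals, two of them unbounded. The same gluing, with constant $\theta_j$, shows that $\R$ is good.
\end{proof}

We record two standard uses of the Cousin property.

\begin{lemma}\label{extend}
Let $M$ have the Cousin property. Let $V\subset M$ be definable and open, and let $h\in\cO(V)$ have a zero set $Z$ which is closed in $M$.
\begin{itemize}
\item[(1)] Let $\chi:M\setminus Z\to\{\pm1\}$ be locally constant and equal to $\sign h$ on $V\setminus Z$. Then there is $\tilde h\in\cO(M)$ which has sign $\chi$ on $M\setminus Z$ and equals $e^wh$ on $V$ for some $w\in\cO(V)$.
\item[(2)] For every $f\in\cO(V)$ there is $\tilde f\in\cO(M)$ with $\tilde f|_V-f\in h^2\cO(V)$.
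\end{itemize}
\end{lemma}

\begin{proof}
We use the cover of $M$ by $V$ and $M\setminus Z$.

(1): On $V\setminus Z$ write $\log|h|=w'-w$ with $w\in\cO(V)$ and $w'\in\cO(M\setminus Z)$. Then $e^wh$ and $\chi e^{w'}$ glue.

(2): Let $\tilde h$ be given by (1) for $h^2$ and $\chi=1$. On $V\setminus Z$ write $f/\tilde h=g+g'$ with $g\in\cO(V)$ and $g'\in\cO(M\setminus Z)$. Then $f-\tilde hg$ and $\tilde hg'$ glue.
\end{proof}

\begin{corollary}\label{restrict}
A closed definable analytic submanifold $Z\subset\R^N$ is the zero set of a function in $\cO(\R^N)$, and the restriction $\cO(\R^N)\to\cO(Z)$ is surjective.
\end{corollary}

\begin{proof}
Consider the points $x$ with a unique nearest point $\pi(x)\in Z$ for the Euclidean distance, such that the addition map from the normal bundle of $Z$ to $\R^N$ is regular at $(\pi(x),x-\pi(x))$. The interior $V$ of this set is definable, and it contains $Z$ by the tubular neighborhood theorem. On $V$ the map $\pi$ is continuous by uniqueness, hence analytic by the inverse function theorem. Apply Lemma~\ref{extend} to $h(x):=E_0(x-\pi(x))$ and to $f\circ\pi$ for $f\in\cO(Z)$.
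\end{proof}

\section{A Splitting Theorem for Gluing Maps}

This section is devoted to the following non-linear analogue of Lemma~\ref{additive}.

\begin{theorem}\label{split}
Let $k$ be a definable analytic map near $P:=\R^N\times\{0\}$ with values in $\R^{N+1}$, and let
\[
\Phi(y,s):=(y,s)+s^2k(y,s).
\]
There are definable analytic maps $\Phi_\pm$ near $\R^N\times\R_\pm$ with values in $\R^{N+1}$ such that $\Phi_+\circ\Phi=\Phi_-$ near $P$, and the map $\Psi$ which equals $\Phi_\pm$ on $\R^N\times\R_\pm$ is a $C^1$ diffeomorphism of $\R^{N+1}$.
\end{theorem}

\subsection{The Local Case}

Let $(\eta,\sigma)$ range over $\C^N\times\C$ and put $D(r):=D^{N+1}(r)$. Let $D_\pm(r)$ be the set of points at distance less than $r$ from
\[
\{0\}\times\bigl(\R_\pm\cup\{\sigma\in\C\mid|\sigma|\geq6\}\bigr).
\]
A holomorphic map $F:D(2)\to\C^{N+1}$ is \emph{admissible} if $\sup|F-\id|<10^{-3}$. Property (3) below will make local splittings at different points fit together.

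\begin{lemma}\label{local}
To every admissible $F$ one can assign holomorphic maps $F_\pm:D_\pm(1/2)\to\C^{N+1}$ with the following properties.
\begin{itemize}
\item[(1)] We have $|F_\pm-\id|\leq1/75$, and $F_+\circ F=F_-$ on $D(1/4)$.
\item[(2)] If $F$ is real, so is $F_\pm$. If $F$ depends holomorphically on parameters, so does $F_\pm$.
\item[(3)] Let $L(\eta,\sigma):=(\eta_0+\mu\eta,\sigma)$ with $|\eta_0|<1/10$ and $|\mu-1|<1/10$. If $F$ and $\hat F$ are admissible and $L\circ\hat F=F\circ L$ near $0$, then $L\circ\hat F_\pm=F_\pm\circ L$ on $D_\pm(1/4)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $r_j:=1+2^{-j}$ and $\tau_j:=2^{-j}/10$, so that $r_{j+1}=r_j-5\tau_j$. Starting from $F_0:=F$ we construct holomorphic maps $F_j=\id+a_j$ on $D(r_j)$ with $|a_j|\leq\tau_j^3$.

Let $F_j$ be given and write $r=r_j$, $\tau=\tau_j$. Put $a_j^\pm:=\mathcal C_\pm^{r-\tau}a_j$, integrating in $\sigma$ with $\eta$ fixed, and $S_j^\pm:=\id+a_j^\pm$. On $D_\pm(r-2\tau)$ the distance from $\sigma$ to the path of integration is at least $\tau$, so $|a_j^\pm|\leq\tau^2$ there. By Cauchy's inequality $a_j^\pm$ has Lipschitz constant $\tau$ on $D(r-3\tau)$. Hence $S_j^-$ is injective on this set, and by the contraction principle it has a holomorphic inverse $D(r-5\tau)\to D(r-4\tau)$. Since $a_j=a_j^--a_j^+$, we have on $D(r-4\tau)$
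\[
|S_j^+\circ F_j-S_j^-|=|a_j^+\circ F_j-a_j^+|\leq\tau\cdot\tau^3\leq\tau_{j+1}^3.
\]
So $F_{j+1}:=S_j^+\circ F_j\circ(S_j^-)^{-1}$ satisfies the required bound on $D(r_{j+1})$, and
\begin{equation}\label{step}
F_{j+1}\circ S_j^-=S_j^+\circ F_j\quad\text{on }D(3/4).
\end{equation}

All $S_j^\pm$ are defined on $D_\pm(1)$, and $\sum_j\tau_j^2=1/75$. Therefore
\[
F_\pm:=\lim_{j\to\infty}S_j^\pm\circ\dots\circ S_0^\pm
\]
exists uniformly on $D_\pm(1/2)$. Property (1) follows from~\eqref{step} and $F_j\to\id$. Property (2) holds because each step preserves reality and holomorphic dependence, and the bounds are uniform.

For (3) we show by induction that $L\circ\hat F_j=F_j\circ L$ on the convex set $D(r_j)\cap L^{-1}(D(r_j))$. For $j=0$ this is the identity theorem. Assume it for $j$. Then $a_j\circ L=L_0\circ\hat a_j$, where $L_0$ is the linear part of $L$. Since we integrate with $\eta$ fixed, it follows that $L\circ\hat S_j^\pm=S_j^\pm\circ L$ wherever both sides are defined. By~\eqref{step} the assertion for $j+1$ holds on the open set $\hat S_j^-(D(1/4))$, and hence everywhere by the identity theorem. Composing the relations for the $S_j^\pm$ gives (3).
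\end{proof}

\subsection{The Global Case}

\begin{proof}[Proof of Theorem~\ref{split}]
{\bf Step 1: Rescale $\Phi$.}
By Theorem~\ref{uniform} there is a continuous definable $\ell:\R^N\to\R_{>0}$ such that the maps $k((p,0)+\ell(p)z)-k(p,0)$ form a compact family on $\overline D{}^{N+1}(1)$. Let $C$ be a bound for this family, and let $0<\varepsilon<1$ be a constant to be fixed below. By Remark~\ref{gauge} and Lemma~\ref{slow} there is a gauge $\delta$ on $\R^N$ such that for all $p$
\[
4\delta(p)\leq\ell(p),\qquad \delta(p)\bigl(|k(p,0)|+C\bigr)\leq\varepsilon,\qquad |\lambda_p-1|\leq\varepsilon\ \text{ on }\overline D{}^N(3).
\]
The definable analytic automorphism $\Theta(y,\sigma):=(y,\delta(y)\sigma)$ preserves both half spaces. So it suffices to split $\tilde\Phi:=\Theta^{-1}\circ\Phi\circ\Theta$.

For $p\in\R^N$ put $T_p(\eta,\sigma):=(p+\delta(p)\eta,\sigma)$ and $F^p:=T_p^{-1}\circ\tilde\Phi\circ T_p$. With
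\[
\omega:=\lambda_p(\eta)\sigma,\qquad(\kappa',\kappa''):=\delta(p)\,k\bigl(p+\delta(p)\eta,\ \delta(p)\omega\bigr)\in\C^N\times\C
\]
a direct computation gives
\begin{equation}\label{rescaled}
F^p(\eta,\sigma)=\Bigl(\eta+\omega^2\kappa',\ \frac{\omega+\omega^2\kappa''}{\lambda_p(\eta+\omega^2\kappa')}\Bigr).
\end{equation}
On $\overline D{}^{N+1}(2)$ we have $|\omega|\leq4$ and $|(\kappa',\kappa'')|\leq\varepsilon$. We fix $\varepsilon$ so small that~\eqref{rescaled} is defined there and $|F^p-\id|\leq10^{-4}$.

Working piecewise, let $\beta(p)$ consist of the parameters of the compact families for $k$ and $\lambda_p$, together with the bounded quantities $\delta(p)$, $\delta(p)/\ell(p)$ and $\delta(p)k(p,0)$. Let $B$ be the closure of the range of $\beta$. The estimates above persist on $B$ by continuity. Hence~\eqref{rescaled} has the form $F^p=H(\beta(p),\cdot)$ with $H$ holomorphic near $B\times\overline D{}^{N+1}(2)$, and $H(\beta,\cdot)$ is admissible for all $\beta$ in a complex neighborhood of $B$.

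\medskip
{\bf Step 2: Define the factors and prove definability.}
For $p\in\R^N$ and real $\sigma$ with $\pm\sigma>-1/4$ put
\[
\tilde\Phi_\pm(p,\sigma):=T_p\bigl(F^p_\pm(0,\sigma)\bigr)\in\R^{N+1}.
\]
By Lemma~\ref{local}(2) we have piecewise $F^p_\pm(0,\sigma)-(0,\sigma)=H_\pm(\beta(p),\sigma)$, where $H_\pm$ is holomorphic and bounded for $\beta$ near $B$ and $(0,\sigma)\in D_\pm(1/2)$. This includes all $\sigma$ with $|\sigma|>6$. By Riemann's extension theorem $H_\pm$ is holomorphic at $\sigma=\infty$ as well. So $\tilde\Phi_\pm$ is definable by Remark~\ref{basic}(1).

\medskip
{\bf Step 3: Prove analyticity and the functional equation.}
Fix $p$. For $q$ close to $p$, Lemma~\ref{local}(3) applies to $F=F^p$, $\hat F=F^q$ and $L=T_p^{-1}\circ T_q$. It gives
\[
\tilde\Phi_\pm(q,\sigma)=(T_p\circ F^p_\pm\circ T_p^{-1})(q,\sigma).
\]
So $\tilde\Phi_\pm$ is analytic. By the identity theorem the last formula then holds whenever $|q-p|<\delta(p)/2$ and $\pm\sigma>-1/4$. Lemma~\ref{local}(1) now yields $\tilde\Phi_+(\tilde\Phi(p,\sigma))=\tilde\Phi_-(p,\sigma)$ for $|\sigma|<1/8$.

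\medskip
{\bf Step 4: Prove that the glued map is a diffeomorphism.}
The map $\tilde\Phi$ agrees with the identity to first order along $P$. So $\tilde\Phi_+$ and $\tilde\Phi_-$ agree to first order along $P$ and glue to a $C^1$ map $\tilde\Psi$. By Cauchy's inequality the differential of $F^p_\pm$ at a point of $\{0\}\times\R_\pm$ is within $2/75$ of the identity. Hence $\tilde\Psi$ is a local diffeomorphism. It is proper because $\delta\leq1$ implies $|\tilde\Psi-\id|\leq1/75$. Thus it is a covering map of $\R^{N+1}$, and therefore a diffeomorphism.
\end{proof}

\section{The Embedding Theorem}

\begin{lemma}\label{glue}
Let the manifold $M$ be the union of two definable open sets $U_1,U_2$ which are affine and have the Cousin property. Then $M$ is affine.
\end{lemma}

\begin{proof}
Let $e_j:U_j\to\R^{N_j}$ be definable analytic closed embeddings, and put $V:=U_1\cap U_2$ and $N:=N_1+N_2$.

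\medskip
{\bf Step 1: Cut $M$.}
Let $g_j$ be $E_0\circ e_j$ on $U_j$ and $+\infty$ elsewhere. Its sublevel sets are compact, hence closed in the Hausdorff space $M$. So $g_j:M\to[0,\infty]$ is continuous, and so is $h:=g_1-g_2:M\to[-\infty,\infty]$. The sets $M_-:=\{h\leq0\}\subset U_1$ and $M_+:=\{h\geq0\}\subset U_2$ are closed in $M$. Their intersection $Z$ is the zero set of $h|_V\in\cO(V)$.

\medskip
{\bf Step 2: Make the embeddings agree to first order along $Z$.}
Write $\equiv$ for congruence on $V$ modulo $h^2\cO(V)$. By Lemma~\ref{extend}(1) there is $h_j\in\cO(U_j)$ which has the same sign as $h$ and equals $e^{w_j}h$ on $V$. By Lemma~\ref{extend}(2) there is $\tilde w_j\in\cO(U_j)$ with $\tilde w_j\equiv w_j$. Replacing $h_j$ by $e^{-\tilde w_j}h_j$ we achieve $h_j\equiv h$. In the same way choose $\tilde e_1\in\cO(U_2)^{N_1}$ and $\tilde e_2\in\cO(U_1)^{N_2}$ with $\tilde e_j\equiv e_j$. Then
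\[
\phi_1:=(e_1,\tilde e_2,h_1):U_1\to\R^{N+1},\qquad\phi_2:=(\tilde e_1,e_2,h_2):U_2\to\R^{N+1}
\]
are closed embeddings, and $\phi_2-\phi_1=h_1^2k_0$ on $V$ for some $k_0\in\cO(V)^{N+1}$. Let $\phi$ be $\phi_1$ on $M_-$ and $\phi_2$ on $M_+$. This map is continuous and proper. It is injective because its last coordinate has the sign of $h$.

\medskip
{\bf Step 3: Correct $\phi$.}
The closed set $\phi_1(U_1\setminus V)$ is disjoint from $P=\R^N\times\{0\}$. For a suitable gauge $\delta$ it is disjoint from $W:=\{(y,s)\mid|s|<\delta(y)\}$. The set $W$ is Euclidean, and $\phi_1(V)\cap W=\phi_1(U_1)\cap W$ is a closed submanifold of it. By Corollary~\ref{restrict} there is $k\in\cO(W)^{N+1}$ with $k\circ\phi_1=k_0$ on $\phi_1^{-1}(W)$. So $\Phi(y,s):=(y,s)+s^2k(y,s)$ satisfies $\Phi\circ\phi_1=\phi_2$ near $Z$.

Take $\Phi_\pm$ and $\Psi$ from Theorem~\ref{split}. Then $\Phi_-\circ\phi_1=\Phi_+\circ\phi_2$ near $Z$. Hence the definable map $\Psi\circ\phi$ equals $\Phi_-\circ\phi_1$ near $M_-$ and $\Phi_+\circ\phi_2$ near $M_+$. It is therefore an analytic immersion. It is proper and injective because $\phi$ and $\Psi$ are.
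\end{proof}

A \emph{vector bundle} on $M$ is given by a cover and definable analytic transition matrices. Its total space is again a manifold.

\begin{lemma}\label{bundle}
A vector bundle whose total space is affine has a definable analytic scalar product and is a direct summand of a trivial bundle.
\end{lemma}

\begin{proof}
Differentiate an embedding of the total space into $\R^N$ along the fibers, at the zero section. This identifies the bundle with a subbundle of $M\times\R^N$. Restrict the Euclidean scalar product and use the orthogonal projection.
\end{proof}

The following result contains Theorem A.

\begin{theorem}\label{embed}
Every manifold $M$ has the Cousin property and a definable analytic closed embedding into $\R^{2n+1}$, where $n=\dim M$.
\end{theorem}

\begin{proof}
Let $\mathcal M_m$ be the class of manifolds, of arbitrary dimension, which have a cover by $m$ Euclidean sets. By Lemma~\ref{charts} every manifold belongs to some $\mathcal M_m$. The members of $\mathcal M_1$ are affine.

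Suppose that all members of $\mathcal M_m$ are affine. We show that they have the Cousin property. Let $(f_{ab})$ be a Cousin datum on $M\in\mathcal M_m$. Form the bundle $E$ of rank two with a frame $(\epsilon,\epsilon_a)$ over $U_a$, where $\epsilon$ is a global section and $\epsilon_a-\epsilon_b=f_{ab}\epsilon$. Over a Euclidean set the datum has a solution $(g_a)$ by Theorem~\ref{cousin}, and $(\epsilon,\epsilon_a-g_a\epsilon)$ trivializes $E$ there. So the total space of $E$ belongs to $\mathcal M_m$. By Lemma~\ref{bundle} there is a scalar product on $E$, and the functions $\langle\epsilon_a,\epsilon\rangle/\langle\epsilon,\epsilon\rangle$ form a solution on $M$.

By Lemma~\ref{glue} all members of $\mathcal M_{m+1}$ are now affine. By induction, every manifold is affine and has the Cousin property.

Finally let $M$ be closed in $\R^N$ with $N>2n+1$. The closure of the set of secant directions of $M$ is a definable subset of $\mathbb P^{N-1}(\R)$ of dimension at most $2n$. The projection along a direction outside this set is bi-Lipschitz on $M$, hence a closed embedding into $\R^{N-1}$. Repeat this until $N=2n+1$.
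\end{proof}

\section{Coherent Sheaves}

The \textbf{definable site} of a manifold $M$ consists of its definable open subsets and their covers (see~\cite{BBT,EJP}). All sheaves live on this site, and $\cO_M$ is the sheaf $U\mapsto\cO(U)$. An $\cO_M$-module $\cF$ is \textbf{of finite type} if it is a quotient of some $\cO^p$ on each member of a cover. It is \textbf{coherent} if in addition the kernel of every morphism $\cO_U^p\to\cF|_U$ is of finite type.

The stalk $\cO_x$ at $x\in M$ is the full ring of convergent power series, because restricted analytic functions are definable. Passing to the stalk at $x$ is an exact functor.

\begin{fact}[Bakker et al.~{\cite[Theorem 2.21]{BBT}}]\label{oka}
The sheaf of definable holomorphic functions on the definable site of $\C^n$ is coherent.
\end{fact}

\begin{lemma}
The sheaf $\cO_M$ is coherent.
\end{lemma}

\begin{proof}
Let $U\subset\R^n$ be definable and open and let $f_1,\dots,f_p\in\cO(U)$. Extend these functions by Corollary~\ref{complex}. By Fact~\ref{oka} the common domain of the extensions has a cover $(V_i)$ such that their relations are generated on $V_i$ by finitely many sections $G_{i\nu}$. The real and imaginary parts of the $G_{i\nu}$ on $V_i\cap U$ are relations among the $f_j$. Conversely, a relation on a definable open $U'\subset V_i\cap U$ extends, by Corollary~\ref{complex} and the identity theorem, to a relation on a definable open subset of $V_i$. On the members of a cover it is a combination of the $G_{i\nu}$. Now take real parts at real points.
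\end{proof}

As usual it follows that the coherent modules are those which have a finite presentation on the members of a cover, and that kernels of morphisms between them are coherent (see~\cite[Section 2.2]{BBT}).

We call an abelian sheaf $\cF$ a \textbf{Cousin sheaf} if the difference map $\cF(U)\oplus\cF(V)\to\cF(U\cap V)$ is surjective for all definable open $U,V$. Theorem~\ref{embed}, applied to $U\cup V$, shows that $\cO_M$ is a Cousin sheaf. The next lemma is a standard argument for sites with finite covers.

\begin{lemma}\label{acyclic}
Let $0\to\cF'\to\cF\to\cF''\to0$ be exact and let $\cF'$ be a Cousin sheaf. Then $\cF(U)\to\cF''(U)$ is surjective for all $U$. If $\cF$ is a Cousin sheaf too, so is $\cF''$. Cousin sheaves have no higher cohomology.
\end{lemma}

\begin{proof}
A section of $\cF''$ lifts on the members of a cover. Lifts on two open sets differ on the intersection by a section of $\cF'$, so they can be corrected to agree. Induction on the size of the cover proves the first assertion, and the second follows from it. Injective sheaves have surjective restriction maps and so are Cousin sheaves. Thus an injective resolution of a Cousin sheaf breaks into short exact sequences of Cousin sheaves, and these remain exact on global sections.
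\end{proof}

\begin{proof}[Proof of Theorem B]
The rings $\cO_x$ are regular, so the stalks of a coherent module $\cF$ have projective dimension at most $\dim M$. Let $d$ be a bound for these projective dimensions. We show by induction on $d$, for all manifolds at once, that $\cF$ is a quotient of some $\cO_M^N$ and a Cousin sheaf. By Lemma~\ref{acyclic} this suffices. We may assume that $M$ is connected.

$d=0$: The stalks are free, so every presentation matrix of $\cF$ has locally constant rank. Where a minor of this size does not vanish, $\cF$ is free. These sets form a cover, so $\cF$ is the sheaf of sections of a vector bundle. By Theorem~\ref{embed} and Lemma~\ref{bundle} it is a direct summand of some $\cO_M^N$.

$d-1\to d$: The inductive hypothesis applies to the kernel of any epimorphism $\cO_U^p\to\cF|_U$. So this kernel is a Cousin sheaf, and the epimorphism is surjective on sections over every definable open subset of $U$.

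Let $\alpha_j:\cO^{p_j}\to\cF$ be an epimorphism over $U_j$ for $j=1,2$. Over $U_1\cap U_2$ we then find matrices $\beta,\gamma$ with $\alpha_2\beta=\alpha_1$ and $\alpha_1\gamma=\alpha_2$. Therefore
\[
(\alpha_1,0)\begin{pmatrix}1&\gamma\\0&1\end{pmatrix}=(\alpha_1,\alpha_2)=(0,\alpha_2)\begin{pmatrix}1&0\\\beta&1\end{pmatrix}.
\]
So $(\alpha_1,0)$ and $(0,\alpha_2)$ glue to an epimorphism from a vector bundle on $U_1\cup U_2$ onto $\cF$. By the case $d=0$, the module $\cF$ is generated by finitely many sections over $U_1\cup U_2$. Repeating this along a cover we get an epimorphism $\cO_M^N\to\cF$. Its kernel is a Cousin sheaf, and hence so is $\cF$.
\end{proof}

\begin{corollary}\label{linear}
Let $\alpha$ be a $(q\times p)$-matrix over $\cO(M)$ and let $f\in\cO(M)^q$. If the system $\alpha u=f$ has a formal solution at every point of $M$, it has a solution in $\cO(M)^p$.
\end{corollary}

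\begin{proof}
By Theorem B the kernel of $(\alpha,-f):\cO_M^p\oplus\cO_M\to\cO_M^q$ is generated by finitely many global sections $(u_i,c_i)$. At each point $x$ there is a convergent solution, since completion is faithfully flat. So $c_i(x)\neq0$ for some $i$. Take $u:=\sum c_iu_i/\sum c_i^2$.
\end{proof}

\section{The Ring of Definable Analytic Functions}

\subsection{Noetherianity}

\begin{lemma}\label{stalks}
Let $\mathfrak a\subset\cO(\R^n)$ be an ideal and let $S\subset\R^n$ be definable. There is a finitely generated ideal $\mathfrak b\subset\mathfrak a$ with $\mathfrak a\cO_x=\mathfrak b\cO_x$ for all $x\in S$.
\end{lemma}

\begin{proof}
We use induction on $\dim S$ and may assume that $S$ is an analytic cell. Then $\cO(S)$ is a domain. Taylor expansion at the points of $S$ is a ring homomorphism $\mathcal T:\cO(\R^n)\to\cO(S)[[X_1,\dots,X_n]]$. Let $J$ be the ideal generated by $\mathcal T(\mathfrak a)$.

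Order $\N_0^n$ first by degree and then lexicographically. The initial exponent of a non-zero series is the least exponent occurring in it. By Dickson's lemma there are non-zero $F_1,\dots,F_r\in J$ such that the initial exponent of every non-zero element of $J$ is componentwise at least that of some $F_i$. Let $d\in\cO(S)\setminus\{0\}$ be the product of their initial coefficients. Choose a finitely generated $\mathfrak b\subset\mathfrak a$ such that the $F_i$ lie in the ideal generated by $\mathcal T(\mathfrak b)$.

If $F\in J$ is non-zero, we can cancel the initial term of $dF$ by a multiple of some $F_i$, and the result lies in $J$ again. Hence for $f\in\mathfrak a$ and $N\in\N$ there is $e\in\N$ with
\[
d^e\,\mathcal T(f)\in(F_1,\dots,F_r)+(X_1,\dots,X_n)^N.
\]
Evaluate the coefficients at a point $x\in S$ with $d(x)\neq0$. We find that $f\in\mathfrak b\cO_x$ modulo every power of the maximal ideal, so $f\in\mathfrak b\cO_x$ by Krull's intersection theorem. The zero set of $d$ has smaller dimension than $S$, and the inductive hypothesis applies to it.
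\end{proof}

\begin{fact}[Matsumura~{\cite[Theorem 102]{Ma}}]\label{excellent}
Let $A$ be a regular ring containing a field $k$ of characteristic zero. Suppose that all maximal ideals have height $n$ and a residue field algebraic over $k$, and that there are $k$-derivations $\partial_1,\dots,\partial_n$ and elements $x_1,\dots,x_n$ of $A$ such that $(\partial_ix_j)$ is the identity matrix. Then $A$ is excellent.
\end{fact}

\begin{proof}[Proof of Theorem C(1)]
Apply Lemma~\ref{stalks} with $S=\R^n$. Corollary~\ref{linear} gives $\mathfrak a=\mathfrak b$, so $\cO(\R^n)$ is Noetherian. By Theorem~\ref{embed} we may regard $M$ as a closed submanifold of some $\R^N$. By Corollary~\ref{restrict} the ring $\cO(M)$ is a quotient of $\cO(\R^N)$ and hence Noetherian.

The generators of a proper ideal have a common zero, since otherwise the sum of their squares would be a unit. So the maximal ideals are the ideals $\mathfrak m_a$ of the points $a\in M$. By Corollary~\ref{linear} a function vanishing to order $j$ at $a$ lies in the ideal generated by the monomials of degree $j$ in $x_1-a_1,\dots,x_N-a_N$, and so in $\mathfrak m_a^j$. Every jet at $a$ is the jet of a polynomial. Therefore the completion of $\cO(M)$ at $\mathfrak m_a$ is that of $\cO_a$, and $\cO(M)$ is regular of dimension $\dim M$ at every maximal ideal. By Fact~\ref{excellent} the ring $\cO(\R^N)$ is excellent, and so is its quotient $\cO(M)$.
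\end{proof}

\subsection{Sums of Squares and the Real Nullstellensatz}

We need the following consequence of resolution of singularities and the valuative criterion of properness.

\begin{fact}[Hironaka~\cite{Hi}]\label{unif}
Let $A$ be an excellent domain containing $\Q$, let $V\supset A$ be a valuation ring of its fraction field, and let $f_1,\dots,f_l\in A\setminus\{0\}$. There is a finitely generated $A$-subalgebra of $V$ whose localization at the center of $V$ is regular and has a regular system of parameters in which each $f_i$ is a unit times a monomial.
\end{fact}

\begin{theorem}\label{artinlang}
Let $\varphi:\cO(M)\to R$ be a ring homomorphism into a real closed field and let $f_1,\dots,f_l\in\cO(M)$. There is $x\in M$ with $\sign f_i(x)=\sign\varphi(f_i)\in\{-1,0,1\}$ for all $i$.
\end{theorem}

\begin{proof}
Embed $M$ into some $\R^n$, extend the $f_i$, and add an equation of $M$ to the list (Corollary~\ref{restrict}). This reduces the proof to $M=\R^n$. Put $A:=\cO(\R^n)$.

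\medskip
{\bf Step 1: Realize weak inequalities.}
Let $\psi$ be a homomorphism from $A$ to an ordered field and let $g_1,\dots,g_m\in A$ satisfy $\psi(g_i)\geq0$. We claim that all $g_i$ are non-negative at some common point. Otherwise $\mu:=-\min_ig_i$ is positive everywhere, and there is a gauge with $m\delta<\mu$. We have $te^{-t/\delta}\leq\delta$ for all real $t$, and $te^{-t/\delta}\leq t$ for $t\leq0$. Hence
\[
\sum_ig_i\bigl(e^{-g_i/(2\delta)}\bigr)^2\leq-\mu+m\delta<0.
\]
So the left side equals $-u^2$ for a unit $u\in A$. Applying $\psi$ gives a contradiction.

\medskip
{\bf Step 2: Realize signs in a residue field.}
The convex hull $V$ of $\varphi(A)$ in $R$ is a valuation ring with real closed residue field $\bar R$. Let $\bar\varphi:A\to\bar R$ be induced by $\varphi$. If $\bar\varphi(g)>0$, then $1/\varphi(g)\leq\varphi(1+a^2)$ for some $a\in A$. So $\bar\varphi((1+a^2)g-1)\geq0$, and at a real point the inequality $(1+a^2)g-1\geq0$ implies $g>0$. An equation is a pair of weak inequalities. By Step~1, the signs under $\bar\varphi$ of any finitely many elements of $A$ are therefore attained at a point of $\R^n$.

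The same holds for every extension $A[t_1,\dots,t_m]\to\bar R$ of $\bar\varphi$, with a point of $\R^{n+m}$. Indeed, by the Tarski--Seidenberg theorem the solvability in $t$ of finitely many sign conditions depends, in the same way over all real closed fields, only on the signs of finitely many integer polynomials in the coefficients.

\medskip
{\bf Step 3: Realize the signs under $\varphi$.}
Apply Fact~\ref{unif} to $\varphi(A)$, the restriction of $V$ to its fraction field, and the non-zero $\varphi(f_i)$. We get an extension of $\varphi$ to $\varphi:A':=A[t_1,\dots,t_m]\to V$. Let $\mathfrak q$ be its kernel and $\mathfrak p$ the preimage of the maximal ideal of $V$. Both $A'_{\mathfrak p}$ and $(A'/\mathfrak q)_{\mathfrak p}$ are regular. So $A'_{\mathfrak p}$ has a regular system of parameters $y_1,\dots,y_r,z_1,\dots,z_s\in A'$ such that the $z_j$ generate $\mathfrak qA'_{\mathfrak p}$ and the $y_j$ give, up to units, the parameters of Fact~\ref{unif}. Clearing denominators we find $d\in A'\setminus\mathfrak p$ such that in $A'$
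\begin{equation}\label{monomial}
d^2f_i\equiv u_i\,y^{e_i}\pmod{z_1,\dots,z_s},
\end{equation}
where $e_i\in\N_0^r$ and either $u_i=0$ or $u_i\in A'\setminus\mathfrak p$. Replacing $d$ by a multiple we may assume that the $y_j$ and $z_j$ generate $\mathfrak pA'[1/d]$. By excellence we may also assume that $(A'/\mathfrak p)[1/d]$ is regular.

By Step~2 there is a point $a\in\R^{n+m}$ at which $\mathfrak p$ vanishes, $d(a)\neq0$, and $\sign u_i(a)=\sign\varphi(u_i)$ for all $i$. The local ring of $A'$ at $a$ and its quotient by $\mathfrak p$ are regular. There $\mathfrak p$ has height $r+s$ and is generated by the $y_j$ and $z_j$. So these elements are linearly independent in $\mathfrak m_a/\mathfrak m_a^2$. By the proof of Theorem C(1) this is the cotangent space of $\R^{n+m}$ at $a$. Hence the $y_j$ and $z_j$ are part of an analytic coordinate system centered at $a$.

Choose a point close to $a$ at which all $z_j$ vanish and each $y_j$ has the sign of $\varphi(y_j)$. Since $\varphi(z_j)=0$, the congruence~\eqref{monomial} shows that each $f_i$ has the sign of $\varphi(f_i)$ at this point.
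\end{proof}

\begin{proof}[Proof of Theorem C(2) and (3)]
(2): If $f$ is not a sum of squares in the fraction field, it is negative in some ordering of that field. By Theorem~\ref{artinlang} it is negative at a point of $M$.

(3): The stated condition clearly implies that $f$ vanishes on the zero set of $\mathfrak a$. If it fails, there is a prime ideal $\mathfrak p\supset\mathfrak a$ with $f\notin\mathfrak p$ whose residue field has an ordering (see~\cite[Section 4.1]{BCR}). Apply Theorem~\ref{artinlang} to a real closure of this field, to $f$, and to finitely many generators of $\mathfrak a$. We obtain a zero of $\mathfrak a$ at which $f$ does not vanish.
\end{proof}

\section{Discussions and Conclusions}

Real analytic manifolds definable in $\Rae$ combine two kinds of behavior. Like arbitrary real analytic manifolds they embed and satisfy Cartan's theorems, and like affine Nash manifolds they have Noetherian function rings. Our constructions use the freedom to shrink the complex neighborhood of the real points, which is not available in definable complex geometry. They also use that all restricted analytic functions are definable, which is not the case in semialgebraic geometry. We leave two questions open.

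\medskip
{\bf Question 1}

{\it Do Theorems A to C hold in the Pfaffian closure of $\Rae$?}

\medskip
Our proof of Theorem~\ref{present} depends on the description of definable functions by terms, so it does not carry over to this structure.

\medskip
{\bf Question 2}

{\it Can the embeddings of Theorem A be chosen definably in the parameter when $M$ varies in a definable family?}

\medskip
Theorem~\ref{present} allows arbitrary definable parameters, which makes a positive answer plausible. We have not followed the parameters through the later constructions.

\end{document}
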